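# On the success and failure of the bootstrap for asymptotically normal statistics

Claude

*Autonomous unpublished manuscript*

**Abstract.** The bootstrap fails for some asymptotically normal statistics, including Chatterjee's rank correlation and matching estimators. We determine exactly which ones can be bootstrapped, without smoothness, moment, or structural assumptions. A symmetric, asymptotically normal statistic can be defined on tied samples so that Efron's bootstrap is consistent if and only if two conditions hold: it is jointly normal on overlapping samples, and the shares $w_k$ of its variance at Hoeffding order $k$ sum to one and satisfy $\sum_k\{e/(e-1)\}^kw_k\le2$. Consistency jointly with sample means is attainable if and only if the statistic is asymptotically linear. For a regular estimator in a nonparametric model this means efficient, and one explicit rule for ties then always works. We apply these results to a general class of graph-based statistics.

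## 1 Introduction

The question of when Efron's (1979) bootstrap works is as old as the method. Bickel and Freedman (1981) proved consistency for many smooth statistics and gave early counterexamples. A working rule has since taken hold: the bootstrap can be trusted when the statistic is asymptotically normal. For linear statistics this rule is a theorem (Mammen, 1992).

For nonlinear statistics it is false. Abadie and Imbens (2008) showed this for nearest neighbor matching. Lin and Han (2024a) showed it, under independence, for the rank correlation of Chatterjee (2021),
$$\xi_n=1-\frac3{n^2-1}\sum_{i=1}^{n-1}|R_{[i+1]}-R_{[i]}|,$$
where $[1],\dots,[n]$ sorts the pairs $(X_i,Y_i)$ by $X_i$ and $R_i$ is the rank of $Y_i$. Each proof computes the bootstrap moments of one statistic under one treatment of the ties that resampling creates. Lin and Han asked for a general relation between bootstrap failure and the irregularity of graph-based statistics. Behind their question lie two wider ones. Which asymptotically normal statistics can be bootstrapped? When is a failure only an artifact of ties?

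This paper answers these questions for arbitrary symmetric statistics. The starting point is that a resample contains only a fraction $p=1-1/e$ of the observations, and so only a fraction $p^k$ of their $k$-tuples. To be centered at the original statistic, a bootstrap statistic must therefore inflate the variance due to $k$-fold interactions by at least $p^{-k}$. Consistency allows the total variance only to double. Since
$$p^{-1}\approx1.58<2<2.50\approx p^{-2},$$
linear terms fit within this allowance, while no higher-order term does on its own. The harder part of the paper shows that there is exactly one further obstruction.

Our negative results concern resamples whose size is proportional to $n$. They do not affect analytic variance estimators (Lin and Han, 2022) or resampling with $m=o(n)$ (Bickel et al., 1997; Dette and Kroll, 2025).

## 2 Main results

### 2.1 Setup

Let $Z_1,Z_2,\dots$ be i.i.d. with a nonatomic law $P$ on a standard Borel space. Let $T_n=t_n(Z_1,\dots,Z_n)$, with $t_n$ measurable and symmetric. The main example is $T_n=\sqrt n(\hat\theta_n-\theta)$, but any normalization is allowed. Our only standing assumption is
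$$T_n\Rightarrow N(0,\sigma^2),\qquad\sigma>0.\tag{2.1}$$

Let $Z_1^*,\dots,Z_n^*$ be drawn with replacement from $Z_1,\dots,Z_n$. A *version* of $T_n$ is any measurable function $T_n^*$ of this resample and, if desired, of independent auxiliary randomness. The standard bootstrap uses $t_n(Z_1^*,\dots,Z_n^*)$. The sample has no ties, and the resample has ties with probability tending to one. Choosing a version thus amounts to choosing how to define the statistic on tied samples.

A version is *consistent* if the law of $T_n^*-T_n$ given the data converges weakly to $N(0,\sigma^2)$ in probability. A limit with mean $b\ne0$ is covered by passing to $T_n-b$ and $T_n^*-2b$.

Write $L_n(f)=n^{-1/2}\sum_if(Z_i)$ and $L_n^*(f)=n^{-1/2}\sum_if(Z_i^*)$. Call $(f_n)$ *admissible* if $Pf_n=0$, $\sup_nPf_n^2<\infty$ and $\|f_n\|_\infty=o(\sqrt n)$. A version is *jointly consistent* if, for every admissible $(f_n)$, the bounded Lipschitz distance between the conditional law of
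$$\big(T_n^*-T_n,\ L_n^*(f_n)-L_n(f_n)\big)$$
and the law of $(T_n,L_n(f_n))$ tends to zero in probability. This is what one needs in order to combine an estimator with sample averages, as in the delta method or a Hausman test.

We call $T_n$ *asymptotically linear* if $T_n=L_n(\psi_n)+o_P(1)$ for an admissible $(\psi_n)$. By truncation, this includes a fixed centered influence function $\psi\in L^2(P)$.

Two more notions are needed. A *trimming* of statistics $R_n$ is a sequence of statistics $\bar R_n$ with $\bar R_n-R_n\to0$ in probability and $\bar R_n^2$ uniformly integrable. If $R_n$ has a weak limit with finite variance, truncation at a slowly growing level gives a trimming. Any two trimmings differ by $o(1)$ in $L^2$. Let $v_{n,k}$ be the variance of the order-$k$ Hoeffding component of $\bar R_n$. A *spectrum* of $R_n$ is any coordinatewise subsequential limit $(v_k)_{k\ge1}$ of $(v_{n,k})_{k\ge1}$.

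Finally, for a set $A$ of $n$ positive integers, write $T(A)=t_n((Z_i)_{i\in A})$. We say that $T_n$ is *jointly normal on overlapping samples* if, for every $J$ and all deterministic $n$-sets $A_{n,1},\dots,A_{n,J}$, every subsequential weak limit of $(T(A_{n,1}),\dots,T(A_{n,J}))$ is normal, possibly singular.

### 2.2 Theory

**Theorem 2.1 (Bootstrap consistency).** *Under (2.1), $T_n$ has a consistent version if and only if*

*(i) $T_n$ is jointly normal on overlapping samples, and*

*(ii) every spectrum of $T_n$ satisfies*
$$\sum_{k\ge1}v_k=\sigma^2\qquad\text{and}\qquad\sum_{k\ge1}\Big(\frac e{e-1}\Big)^kv_k\le2\sigma^2.$$
*When these conditions hold, the version can be chosen symmetric and nonrandomized.*

Both conditions involve only samples without ties. To compute the spectrum, note that if $|A|=|A'|=n$ and $|A\cap A'|/n\to\rho<1$, then along the relevant subsequence
$$\operatorname{Cov}\big(\bar T(A),\bar T(A')\big)=\sum_kv_{n,k}\binom{|A\cap A'|}k\Big/\binom nk\longrightarrow\sum_kv_k\rho^k.\tag{2.2}$$

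Condition (ii) forces $v_1\ge(4-e-2/e)\sigma^2\approx0.546\,\sigma^2$, and this bound is attained. To see this, let $Z_i=(\epsilon_{i0},\epsilon_{i1},\dots)$ consist of independent signs, and put
$$T_n=\sqrt{\frac wn}\sum_{i=1}^n\epsilon_{i0}+\sqrt{\frac{1-w}{n\binom n2}}\ \sum_{j=1}^n\sum_{i<l\le n}\epsilon_{ij}\epsilon_{lj}.$$
Lyapunov's theorem, applied to the sum over $j$, gives (i). The spectrum is $(w,1-w,0,\dots)$, so a consistent version exists exactly when $w\ge4-e-2/e$.

Condition (i) is not redundant. Multiply a standardized mean of bounded variables by $(-1)^N$, where $N$ counts the observations in a set of probability $\delta/n$. Then (2.2) equals $\rho e^{-4\delta(1-\rho)}$, so (ii) holds for small $\delta>0$. But the limit on two half-overlapping samples is a mixture of normals with opposite correlations.

The first example shows that consistency alone does not force linearity. Joint consistency does.

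**Theorem 2.2 (Joint consistency).** *Under (2.1), a version $T_n^*$ is jointly consistent if and only if there is an admissible $(\psi_n)$ with*
$$T_n=L_n(\psi_n)+o_P(1)\qquad\text{and}\qquad T_n^*=L_n^*(\psi_n)+o_P(1).\tag{2.3}$$
*In particular, a jointly consistent version exists if and only if $T_n$ is asymptotically linear.*

Thus the usual proof of bootstrap validity, which linearizes the statistic on both the sample and the resample, covers every case of joint consistency. Three familiar forms of ordinary consistency also force linearity.

**Corollary 2.1.** *Under (2.1), $T_n$ is asymptotically linear in each case below. The resampled statistics may be arbitrary functions of their resamples, and conditional limits are in probability.*

*(a) For arbitrarily small $c>0$ and a resample of size $\lfloor cn\rfloor$, $\sqrt c\,(T_n^*-T_n)$ has conditional limit $N(0,\sigma^2)$.*

*(b) In the iterated bootstrap, for every depth $r$, $T_n^{(r)}-T_n^{(r-1)}$ has limit $N(0,\sigma^2)$ given all earlier generations, where $T_n^{(0)}=T_n$.*

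*(c) For a random half-sample drawn without replacement, $T_n^*-T_n$ has conditional limit $N(0,\sigma^2)$.*

Case (a) follows from consistency for all resample sizes, the form proved for the mean by Bickel and Freedman (1981). Case (c) is a converse to the half-sample case of Wu (1990).

The versions that prove sufficiency above depend on $P$. For estimators with a fixed influence function, one rule works for all $P$ at once. Given symmetric real-valued estimators $\hat\theta_m$, $m\ge1$, and a sample of size $n$, let $S_j$ be the set of values occurring at least $j$ times, and let $n_j=|S_j|$. If $n_j\ge j$, let $\tilde\theta_j$ be the median of the estimator over all subsets of $S_j$ of size $\lfloor n_j/j\rfloor$. Otherwise let $\tilde\theta_j=\tilde\theta_1$. Define
$$\hat\theta_n^\sharp=\sum_{j\ge1}\frac{n_j}n\,\tilde\theta_j .$$
On samples without ties, $\hat\theta_n^\sharp=\hat\theta_n$.

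**Theorem 2.3 (A universal rule for ties).** *If $\sqrt n(\hat\theta_n-\theta)=L_n(\psi)+o_P(1)$ for a centered $\psi\in L^2(P)$, then the standard bootstrap of $\hat\theta_n^\sharp$ is jointly consistent.*

Now let $\theta$ have efficient influence function $\tilde\psi$ in the nonparametric model, and let $T_n=\sqrt n(\hat\theta_n-\theta)$. Call $\hat\theta_n$ *regular* if, for every admissible $(f_n)$, we have $T_n-P(f_n\tilde\psi)\Rightarrow N(0,\sigma^2)$ under sampling from $(1+n^{-1/2}f_n)\,dP$. This is the usual notion, with scores allowed to vary with $n$.

**Corollary 2.2 (Efficiency).** *A regular estimator has a jointly consistent version if and only if it is efficient, that is, $T_n=L_n(\tilde\psi)+o_P(1)$. In that case $\hat\theta_n^\sharp$ provides one.*

Earlier necessary and sufficient conditions restrict the form of the statistic or of the model. They concern empirical processes (Giné and Zinn, 1990), linear statistics (Mammen, 1992), the parametric bootstrap (Beran, 1997), directionally differentiable maps (Fang and Santos, 2019), and statistics approximable by functions with small derivatives (Austern and Syrgkanis, 2020). The view that the Hoeffding decomposition governs the bootstrap, and that linearity is essentially necessary, is associated with van Zwet and Mammen; see Mammen (1992) and Bickel et al. (1997). Theorem 2.2 proves this view for joint consistency. Theorem 2.1 shows exactly how far it fails for ordinary consistency.

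For kernel U-statistics, Cattaneo et al. (2014) found that the bootstrap inflates the quadratic term. Cattaneo and Jansson (2022) showed that the standard bootstrap can fail for efficient estimators, and can succeed for estimators that are inefficient because of bias. Tang and Westling (2024) give sufficient conditions for bootstrapping asymptotically linear estimators. By Theorem 2.3, any failure for an estimator with a fixed influence function can be removed by changing its values on ties. This includes the U-statistic counterexample of Bickel and Freedman (1981).

We do not treat the recentered root $T_n^*-E[T_n^*\mid Z_1,\dots,Z_n]$, which Lin and Han (2024a) also study. It does not involve the value of the statistic on the original sample. A version that outputs independent $N(0,\sigma^2)$ noise makes it consistent for every $T_n$, so it has no informative characterization of the present kind.

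### 2.3 Graph-based statistics

Let $Z=(X,Y)$, with $X\in\mathbb R^d$ and $Y$ in a Polish space. Let $\mathcal G_n$ be a loopless multigraph on the sample, determined by the $X_i$. Call it *local* if its degrees lie between $1$ and a constant and, for every $\epsilon>0$, the expected number of edges longer than $\epsilon$ is $o(n)$. When distances have no ties, examples include nearest neighbor graphs with a fixed number of neighbors, the minimal spanning tree, and the path through the ordered sample on the line.

**Theorem 2.4 (Graph-based statistics).** *For no constants $a_n$ is $n^{-1/2}(H_n-a_n)$ asymptotically linear in either of the following cases.*

*(i) $H_n=\sum_{\{i,j\}\in\mathcal G_n}h(Y_i,Y_j)$, where $\mathcal G_n$ is local, $h$ is symmetric and continuous, and*
$$P\{h(Y^1,Y^2)-h(Y^3,Y^2)-h(Y^1,Y^4)+h(Y^3,Y^4)\ne0\}>0$$
*for $Y^1,\dots,Y^4$ drawn independently from the law of $Y$ given the same $X$.*

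*(ii) $H_n=\sum_i(2D_i-1)(1+K_i/M)Y_i$ is $n$ times the matching estimator with $M$ fixed. Here $D_i$ is a binary treatment, and $K_i$ counts how often $i$ is among the $M$ nearest opposite-group neighbors of a unit. We assume that $X$ has a density, that $P(D=1\mid X)$ is bounded away from $0$ and $1$, and that $Y$ is not a function of $X$ among controls.*

*Consequently, whenever such a statistic is symmetric and satisfies (2.1), no version is jointly consistent and all three properties in Corollary 2.1 fail.*

The irregularity responsible for the failure is therefore the interaction between neighbors, which a bounded degree does not average out. This agrees with the consistency of the bootstrap for matching when $M\to\infty$ (Lin and Han, 2024b), and with the inefficiency of graph-based dependence estimators (Dette and Han, 2026).

For Chatterjee's coefficient the criterion is explicit. Put $U=F_Y(Y)$ and
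$$C_X(s,t)=\operatorname{Cov}\{1(U>s),1(U>t)\mid X\},\qquad\tau^2=36\,E\int_0^1\!\!\int_0^1C_X(s,t)^2\,ds\,dt.$$

**Theorem 2.5 (Chatterjee's rank correlation).** *Let $F_{X,Y}$ be continuous, with $Y$ not a function of $X$. Put $T_n=\sqrt n(\xi_n-E\xi_n)$ and $\sigma^2=\lim n\operatorname{Var}\xi_n$. Then $\tau>0$, and the spectrum is $v_1=\sigma^2-\tau^2$ and $v_k=2^{1-k}\tau^2$ for $k\ge2$. No version is jointly consistent. A consistent version exists if and only if*
$$\tau^2\le\frac{(e-2)^2}{2e}\,\sigma^2\approx0.095\,\sigma^2.$$

Under independence $\tau^2=\sigma^2=2/5$. The failure that Lin and Han (2024a) found for $\sqrt n(\xi_n^*-\xi_n)$ thus survives every treatment of ties, including jittering and the removal of duplicates.

## 3 Proofs of Theorems 2.1 and 2.2

We first fix notation. Write $[\![n]\!]=\{1,\dots,n\}$, $\|\cdot\|$ for the $L^2$ norm, and $E^*$ for expectation given the data. Let $\Pi_k$ be the projection onto Hoeffding order $k$, and $\Pi_{>k}=\sum_{l>k}\Pi_l$. Let $E_i$ integrate out $Z_i$, and put $\Delta_i=I-E_i$.

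The operator $N_\rho=\sum_k\rho^k\Pi_k$ has a probabilistic form. Take independent Bernoulli$(\rho)$ variables $\eta_i$. Let $\tilde Z_i=Z_i$ if $\eta_i=1$, and let $\tilde Z_i$ be a fresh draw from $P$ otherwise. Then $N_\rho h(Z)=E[h(\tilde Z)\mid Z]$.

Let $\Xi$ denote all resampling randomness, and $S\subset[\![n]\!]$ the exchangeable set of indices that were drawn. Put $\pi_k=P([\![k]\!]\subset S)$, which is nonincreasing in $k$. If $|S|/n\to\alpha$ in probability, then $\pi_k\to\alpha^k$. For Efron's bootstrap $\alpha=p=1-1/e$.

The first lemma is a form of the known smoothing effect of bagging (Buja and Stuetzle, 2006; Soloff et al., 2024).

**Lemma 3.1.** *If $F$ is a square-integrable, possibly complex, function of $\Xi$ and $(Z_i)_{i\in S}$, then $\sum_{k\ge1}\pi_k^{-1}\|\Pi_kE^*F\|^2\le\operatorname{Var}F$, with the convention $0/0=0$.*

**Lemma 3.2.** *Let $|S|/n\to\alpha\in(0,1)$ in probability, and let $R_n^*$ be a function of $\Xi$ and $(Z_i)_{i\in S}$. Suppose that $R_n\Rightarrow\mu$ and that the conditional law of $R_n^*-R_n$ converges to $\nu$ in probability, where $\mu$ and $\nu$ have finite variances. Then every spectrum of $R_n$ satisfies*
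$$\sum_kv_k=\operatorname{Var}\mu,\qquad\sum_k\alpha^{-k}v_k\le\operatorname{Var}\mu+\operatorname{Var}\nu.$$

In particular, if $T_n$ has a consistent version, then condition (ii) of Theorem 2.1 holds and
$$\limsup_n\|\Pi_{>k}\bar T_n\|^2\le2\sigma^2p^k.\tag{3.1}$$
The next lemma says that consistency also prevents single observations from mattering.

**Lemma 3.3.** *Suppose $T_n$ has a consistent version. Let $\varphi$ be bounded and Lipschitz, $\rho\in(0,1)$ and $r>2$. Then $nE|\Delta_1N_\rho\varphi(T_n)|^r\to0$.*

This allows us to replace the data by Gaussian variables, following the invariance principle of Mossel et al. (2010). Fix an orthonormal basis $1,b_1,b_2,\dots$ of $L^2(P)$ and independent standard normal variables $\zeta_{ij}$. Given a square-integrable function $h$ of the data, expand it in the product basis and replace each $b_j(Z_i)$ by $\zeta_{ij}$. Call the result $\Phi h$. The map $\Phi$ is a linear isometry that sends Hoeffding order $k$ into the $k$th Wiener chaos. We also write $\Pi_k$ for the projection onto that chaos.

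**Lemma 3.4.** *Suppose $T_n$ has a consistent version. Let $\varphi_1,\dots,\varphi_J$ be Lipschitz, and let $H_a=\varphi_a(\bar T(A_{n,a}))$ for deterministic $n$-sets $A_{n,a}$. Then the bounded Lipschitz distance between the laws of $(H_a)_{a\le J}$ and $(\Phi H_a)_{a\le J}$ tends to zero.*

On Gaussian space we use two published results. Write $I_k$ for the multiple Wiener integral, and $\otimes_r$ for the contraction of $r$ variables.

- **(NP)** If $\operatorname{Var}I_k(f_n)$ converges and $\|f_n\otimes_rf_n\|\to0$ for $0<r<k$, then $I_k(f_n)$ has a normal limit (Nualart and Peccati, 2005).
- **(PT)** A vector of multiple integrals of fixed orders has a normal limit if its covariance matrix converges and each coordinate has a normal limit (Peccati and Tudor, 2005).

The following rigidity lemma is the main step toward condition (i).

**Lemma 3.5.** *Let $F_n$ be real Gaussian functionals, bounded in $L^2$, with $F_n\Rightarrow N(0,\sigma^2)$ and $\lim_k\limsup_n\|\Pi_{>k}F_n\|=0$. Suppose that for each real $t$ there are a constant $C_t$ and an $L^2$-bounded sequence $h_{n,t}$ such that*
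$$h_{n,t}-e^{itF_n}\to0\text{ in probability},\qquad\limsup_n\|\Pi_{>k}h_{n,t}\|\le C_tp^{k/2}\ \text{ for all }k.$$
*Then, for each $k\ge1$, every subsequential weak limit of $\Pi_kF_n$ is normal.*

For the converse direction, write $\Pi_k\bar T_n=\sum_{|A|=k}g_{n,k}(Z_A)$. For $B\subset[\![n]\!]$ put $U_k(B)=\sum_{A\subset B,\,|A|=k}g_{n,k}(Z_A)$. Different orders are orthogonal, and
$$E\,U_k(B)U_k(B')=v_{n,k}\binom{|B\cap B'|}k\Big/\binom nk.\tag{3.2}$$

**Lemma 3.6.** *Assume condition (i) of Theorem 2.1. For deterministic $B_{n,a}\subset[\![n]\!]$, the vector $(U_k(B_{n,a}))_{1\le k\le K,\,a\le J}$ converges to the corresponding centered normal law along any subsequence on which its covariance matrix converges.*

**Proof of Theorem 2.1.** *Necessity.* Lemma 3.2 gives (ii). For (i), consistency yields
$$E^*e^{itT_n^*}=e^{-\sigma^2t^2/2}e^{it\bar T_n}+o_P(1).$$
The error is bounded, so it also vanishes in $L^2$. Lemma 3.1 then gives
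$$\limsup_n\|\Pi_{>k}e^{it\bar T_n}\|\le e^{\sigma^2t^2/2}p^{k/2}.$$

Put $F_n=\Phi\bar T_n$ and $h_{n,t}=\Phi e^{it\bar T_n}$. Apply Lemma 3.4 to the functions $x$, $\cos tx$ and $\sin tx$ on a single sample. It shows that $F_n\Rightarrow N(0,\sigma^2)$ and $h_{n,t}-e^{itF_n}\to0$ in probability. Together with (3.1), this verifies the hypotheses of Lemma 3.5. Hence all weak limits of $\Pi_kF_n$ are normal.

For any $n$-sets $A_{n,a}$, the variable $\Pi_k\Phi\bar T(A_{n,a})$ lies in the $k$th chaos and has the law of $\Pi_kF_n$. By (PT), these variables, for $1\le k\le K$ and $a\le J$, have only jointly normal limits. Letting $K\to\infty$ by (3.1), the same is true of $(\Phi\bar T(A_{n,a}))_{a\le J}$. Lemma 3.4 transfers this to $(T(A_{n,a}))_{a\le J}$.

*Sufficiency.* Fix $K$ and put
$$M_K(S)=\sum_{k=1}^K\{p^{-k}U_k(S)-U_k([\![n]\!])\},\qquad s_{n,K}^2=\sum_{k=1}^K(p^{-k}-1)v_{n,k}.$$
By (ii), $\limsup_ns_{n,K}^2\le\sigma^2$. Let $c_{n,K}^2=(\sigma^2-s_{n,K}^2)_+$. Let $\chi_n$ be the standardized value of $|S|$, which converges to $N(0,1)$ (Weiss, 1958).

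Take a second, independent resample, with corresponding $S'$ and $\chi_n'$. In probability, $|S|/n$ and $|S'|/n$ tend to $p$, and $|S\cap S'|/n$ tends to $p^2$. Condition on both sets. By (3.2), $M_K(S)$ and $M_K(S')$ then have variance $s_{n,K}^2+o_P(1)$ and covariance $o_P(1)$. By Lemma 3.6, along subsequences, they are asymptotically independent normal variables, independent of $(\chi_n,\chi_n')$. Therefore
$$\big(M_K(S)+c_{n,K}\chi_n,\ M_K(S')+c_{n,K}\chi_n'\big)\Rightarrow N(0,\sigma^2I_2).$$

The two coordinates are i.i.d. given the data. So the conditional characteristic function of the first coordinate has mean tending to $e^{-\sigma^2t^2/2}$ and variance tending to zero. Its conditional law thus converges to $N(0,\sigma^2)$ in probability. This remains true for $K=K_n\to\infty$ sufficiently slowly.

Define
$$T_n^*=\sum_{k=1}^{K_n}p^{-k}U_k(S)+c_{n,K_n}\chi_n .$$
Since $P$ is nonatomic, this is a symmetric function of the resample. Every spectrum has total mass $\sigma^2$, so $\bar T_n-\sum_{k=1}^{K_n}U_k([\![n]\!])\to0$ in $L^2$. Hence $T_n^*-T_n=M_{K_n}(S)+c_{n,K_n}\chi_n+o_P(1)$, and the version is consistent. ∎

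**Proof of Theorem 2.2.** Suppose (2.3) holds. The empirical covariance matrix of $(\psi_n,f_n)$ differs from the population one by $o_P(1)$, since both sequences are admissible. Lindeberg's theorem, applied to the sample and conditionally to the resample, gives joint consistency.

Conversely, let $T_n^*$ be jointly consistent, and hence consistent. We first show that the linear part of $\bar T_n$ is admissible. Let $\varphi_K$ be truncation at $\pm K$, and write $\Pi_1\varphi_K(T_n)=\sum_ia_{n,K}(Z_i)$. Then
$$\rho\,a_{n,K}(Z_1)=E[\Delta_1N_\rho\varphi_K(T_n)\mid Z_1],$$
so Lemma 3.3 and Jensen's inequality give $nP|a_{n,K}|^3\to0$.

Choose $K_n\to\infty$ so slowly that this persists for $a_n=a_{n,K_n}$ and that $\bar T_n=\varphi_{K_n}(T_n)$ is a trimming. Let $\delta_n=(nP|a_n|^3)^{1/2}$, and let $\psi_n$ be $\sqrt n\,a_n1(|a_n|\le\delta_n)$ minus its mean. Then $(\psi_n)$ is admissible, and $\|\Pi_1\bar T_n-L_n(\psi_n)\|^2\le\delta_n\to0$.

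Put $R_n=T_n-L_n(\psi_n)$ and $R_n^*=T_n^*-L_n^*(\psi_n)$. The fourth moments of $L_n(\psi_n)$ are bounded, so $\bar T_n-L_n(\psi_n)$ is a trimming of $R_n$. Consider a subsequence along which $R_n\Rightarrow\mu$. The law $\mu$ is centered with finite variance, and every spectrum of $R_n$ has $v_1=0$. By joint consistency, $R_n^*-R_n$ has conditional limit $\mu$. Lemma 3.2 gives
$$p^{-2}\operatorname{Var}\mu\le2\operatorname{Var}\mu .$$
Since $p^{-2}>2$, the law $\mu$ is the point mass at zero. Thus both $R_n$ and $R_n^*-R_n$ tend to zero in probability, which is (2.3). ∎

## 4 Auxiliary proofs

### 4.1 Proof of Lemma 3.1

Hold $\Xi$ fixed and write the Hoeffding decomposition $F=\sum_AF_A$. Then $F_A=0$ unless $A\subset S$, and the $A$-component of $E^*F$ is $E^*F_A$. By Cauchy–Schwarz, $|E^*F_A|^2\le\pi_{|A|}E^*|F_A|^2$. Take expectations, sum over $A\neq\emptyset$, and use $\sum_{A\ne\emptyset}E|F_A|^2=E\operatorname{Var}(F\mid\Xi)\le\operatorname{Var}F$. ∎

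### 4.2 Proof of Lemma 3.2

The conditional limit is nonrandom, so $(R_n,R_n^*-R_n)\Rightarrow\mu\otimes\nu$ and $R_n^*\Rightarrow\mu*\nu$. Trim $R_n$ and $R_n^*$ by truncation. The difference $\bar R_n^*-\bar R_n$ has uniformly integrable squares and conditional limit $\nu$. Therefore
$$\Big\|E^*\bar R_n^*-\bar R_n-\int x\,d\nu(x)\Big\|\to0.$$
Apply Lemma 3.1 to $\bar R_n^*$, using $\pi_k\le\pi_K$ for $k>K$. In the limit,
$$\sum_{k\le K}\alpha^{-k}v_k+\alpha^{-K}\Big(\operatorname{Var}\mu-\sum_{k\le K}v_k\Big)\le\operatorname{Var}\mu+\operatorname{Var}\nu .$$
Letting $K\to\infty$ proves both claims. ∎

### 4.3 Proof of Lemma 3.3

Assume $|\varphi|\le1$ and put $u=N_\rho\varphi(T_n)$.

*Step 1: two pointwise bounds.* We claim that
$$\sum_i(\Delta_iu)^2\le\frac\rho{1-\rho},\qquad E[(\Delta_1u)^2\mid Z_2,\dots,Z_n]\le\frac1{(1-\rho)n}.\tag{4.1}$$
The first bound is Bessel's inequality, because
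$$\Delta_iu=(1-\rho)^{-1}E[(\eta_i-\rho)\varphi(t_n(\tilde Z))\mid Z].$$

For the second, $\Delta_1u=\rho\{a(Z_1)-Pa\}$, where $a(z)=E[\varphi(t_n(z,\tilde Z_2,\dots,\tilde Z_n))\mid Z_2,\dots,Z_n]$. Condition also on $\eta_2,\dots,\eta_n$, and let $B$ of them be zero. The corresponding function of $z$ is the projection onto one variable of a symmetric function, bounded by one, of $B+1$ i.i.d. variables. Its variance is at most $1/(B+1)$. By convexity, $\operatorname{Var}_Pa\le E(B+1)^{-1}\le1/\{(1-\rho)n\}$.

By (4.1) and $|\Delta_1u|\le2$, it suffices to prove that $nP(|\Delta_1u|>\epsilon)\to0$ for each $\epsilon>0$. Suppose not. Changing the sign of $\varphi$ if necessary, $\mathcal E=\{\Delta_1u>\epsilon\}$ has probability at least $c/n$ along a subsequence.

*Step 2: two samples that differ in one point.* Draw $Z$ from $P^n$ conditioned on $\mathcal E$, and form $\tilde Z$. Obtain $\tilde Z'$ from $\tilde Z$ by replacing its first coordinate with a fresh draw. Then
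$$E\{\varphi(t_n(\tilde Z))-\varphi(t_n(\tilde Z'))\}=E[\Delta_1u\mid\mathcal E]\ge\epsilon.\tag{4.2}$$

A random permutation of $Z$ has density $\sum_i1(\Delta_iu>\epsilon)/\{nP(\mathcal E)\}$ with respect to $P^n$. This is bounded uniformly in $n$, by the first part of (4.1). By the second part and Chebyshev's inequality, $(Z_2,\dots,Z_n)$ has a uniformly bounded density with respect to $P^{n-1}$. Refreshing coordinates preserves these bounds.

Hence symmetric events of vanishing $P^n$-probability remain negligible for $\tilde Z$, and all events of vanishing $P^n$-probability remain negligible for $\tilde Z'$. In particular, $t_n(\tilde Z)$ and $t_n(\tilde Z')$ are tight.

*Step 3: comparing their bootstrap laws.* Let $\nu_z$ be the law of $T_n^*$ given the data $z$. Let $\nu_z^0$ be its law given also that $1\notin S$. The latter does not depend on $z_1$, so
$$\nu_{\tilde Z}\ge(1-1/n)^n\,\nu^0_{\tilde Z'}.\tag{4.3}$$

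The indicators $1(i\notin S)$ are exchangeable and negatively correlated, so their covariance matrix has norm at most $1/2$. For bounded $g$ it follows that
$$\sum_i\operatorname{Cov}^*\{g(T_n^*),1(i\notin S)\}^2\le\|g\|_\infty^2/2.$$
Under $P^n$ the summands have equal expectations. Thus $\int g\,d\nu^0_z-\int g\,d\nu_z\to0$ in $P^n$-probability.

By Step 2 and consistency, $\nu_{\tilde Z}$ is asymptotically $N(t_n(\tilde Z),\sigma^2)$, and $\nu^0_{\tilde Z'}$ is asymptotically $N(t_n(\tilde Z'),\sigma^2)$. Let $(V,V')$ be a weak limit of $(t_n(\tilde Z),t_n(\tilde Z'))$. Test (4.3) against a countable dense family of nonnegative, compactly supported Lipschitz functions. This gives, almost surely,
$$N(V,\sigma^2)\ge e^{-1}N(V',\sigma^2)\quad\text{as measures}.$$
The ratio of two normal densities with equal variances and different means is unbounded. Hence $V=V'$, contradicting (4.2). ∎

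### 4.4 Proof of Lemma 3.4

Since $\Phi$ is an isometry, we may change each $H_a$ by an arbitrarily small amount in $L^2$. By uniform integrability we may therefore assume that $\varphi_a$ is bounded, and then replace $\bar T$ by $T$. Jensen's inequality gives
$$\|H_a-N_\rho H_a\|^2\le2\operatorname{Lip}(\varphi_a)^2\sum_k(1-\rho^k)v_{n,k}+o(1).$$
By (3.1), the upper limit of the right side vanishes as $\rho\uparrow1$. It thus suffices to treat $u_a=N_\rho H_a$ for fixed $\rho\in[1/2,1)$.

Put $s=\sqrt\rho$ and $r=1+1/\rho\in(2,3]$. Let $\Phi_B$ perform the Gaussian substitution only for indices in $B$. We claim that
$$\|\Phi_BN_sw\|_r\le\|w\|_r\quad\text{for all }w\in L^r.\tag{4.4}$$
The noise on the coordinates outside $B$ is an $L^r$ contraction. Fix those coordinates. On the remaining ones, $\Phi_B$ turns $N_s$ into the Ornstein–Uhlenbeck operator. By Nelson's inequality this operator has norm one from $L^2$ to $L^r$, as $r=1+s^{-2}$ (Janson, 1997, Chapter 5). The Gaussian $L^2$ norm equals the original $L^2$ norm, which is at most the original $L^r$ norm. Integrating over the fixed coordinates proves (4.4).

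Now substitute one index at a time. At index $i$, the vector changes from
$$(\Phi_BE_iu_a+\Phi_B\Delta_iu_a)_a\qquad\text{to}\qquad(\Phi_BE_iu_a+\Phi_{B\cup\{i\}}\Delta_iu_a)_a.$$
Given all other coordinates, the two increments are centered and have the same covariance matrix. For a test function with three bounded derivatives, the second-order Taylor remainder at increment $x$ is at most $C|x|^r$. Since $\Delta_iu_a=N_s\Delta_iN_sH_a$, inequality (4.4) bounds the total change in expectation by
$$C\sum_a\sum_iE|\Delta_iN_sH_a|^r .$$
This tends to zero by Lemma 3.3. The vectors are tight, so these test functions suffice. ∎

### 4.5 Proof of Lemma 3.5

Steps 1 and 2 are a limiting form of the decomposition of Gaussian polynomials into nearly normal ones by De and Servedio (2014). Standard facts about Wiener chaos are taken from Janson (1997).

*Step 1: a limit space.* Fix a free ultrafilter on the integers. Take limits along it of the joint laws of all finite families of tight sequences of Gaussian functionals. By Kolmogorov's extension theorem, each tight sequence is then represented by a random variable on one probability space. The representation respects continuous operations.

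Let $\mathbf H_k$ consist of the variables representing $L^2$-bounded sequences in the $k$th chaos. By hypercontractivity, all their moments are the limiting moments. Thus $\mathbf H_k$ is isometric to a Hilbert space ultraproduct and is closed. The spaces $\mathbf H_k$ are mutually orthogonal, and $\mathbf H_r\mathbf H_s\subset\bigoplus_{k\le r+s}\mathbf H_k$.

Let $F$ represent $(F_n)$, and let $F^{(k)}\in\mathbf H_k$ represent $(\Pi_kF_n)$. The hypotheses and Fatou's lemma give $F=\sum_kF^{(k)}$ and
$$\operatorname{dist}\Big(e^{itF},\ \bigoplus_{l\le k}\mathbf H_l\Big)\le C_tp^{k/2},\tag{4.5}$$
where complex coefficients are allowed.

*Step 2: the limit space is generated by normal variables.* For $k\ge1$, let $\mathbf P_k$ consist of the elements of $\mathbf H_k$ orthogonal to every product $ab$ with $a\in\mathbf H_r$, $b\in\mathbf H_{k-r}$ and $0<r<k$. Suppose $(I_k(f_n))$ represents such an element. For symmetric kernels $a_n,b_n$,
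$$E[I_k(f_n)I_r(a_n)I_{k-r}(b_n)]=k!\,\langle f_n,a_n\otimes b_n\rangle .$$
View $f_n$ as an operator from $r$ variables to $k-r$ variables, and take $a_n,b_n$ to be its top singular vectors. Its operator norm then tends to zero along the ultrafilter. So does $\|f_n\otimes_rf_n\|\le\|f_n\|_{\rm op}\|f_n\|$. By (NP) and (PT), the closed sum $\mathbf P=\bigoplus_k\mathbf P_k$ is a Gaussian Hilbert space.

Let $\mathcal W_k$ be the $L^2$ closure of the polynomials of degree at most $k$ in $\mathbf P$. We claim that $\mathbf H_k\subset\mathcal W_k$, which is clear for $k\le1$. In general, $\mathbf H_k\ominus\mathbf P_k$ is the closed span of the $\mathbf H_k$-components of the products $ab$ above. By induction, $ab\in\mathcal W_k$ and its lower components lie in $\mathcal W_{k-1}$. This proves the claim. Hence $F$ is a function of $\mathbf P$, and (4.5) gives $\operatorname{dist}(e^{itF},\mathcal W_k)\le C_tp^{k/2}$.

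*Step 3: $F$ is quadratic in every direction.* Fix a unit vector $G\in\mathbf P$ and expand
$$e^{itF}=\sum_mc_m\,\mathrm{He}_m(G)/\sqrt{m!},$$
where $\mathrm{He}_m$ are the Hermite polynomials and the $c_m$ are functions of $\mathbf P\ominus\mathbb RG$. Step 2 gives $\sum_{m>k}E|c_m|^2\le C_t^2p^k$. So $\sum_m\beta^{-m}|c_m|^2<\infty$ almost surely, for any $\beta\in(p,1)$. Mehler's formula gives
$$\sum_m\beta^m|\mathrm{He}_m(z)|^2/m!\le Ce^{C|z|^2}\qquad(z\in\mathbb C).$$

Condition on $\mathbf P\ominus\mathbb RG$ and let $t\in\{\pm1,\pm\sqrt2\}$. By Cauchy–Schwarz, $e^{itF}$, as a function of $G$, agrees almost everywhere with an entire function of order at most two. The functions for $t$ and $-t$ have product one, so they have no zeros. By Hadamard's theorem they are exponentials of polynomials of degree at most two. Therefore, almost everywhere,
$$F=q_1(G)+2\pi m_1(G)=q_2(G)+\sqrt2\,\pi m_2(G),$$
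with $q_1,q_2$ such polynomials and $m_1,m_2$ integer valued. The polynomial $q_1-q_2$ takes countably many values almost everywhere, so it is constant. Since $\sqrt2$ is irrational, $m_1$ is constant. Thus $F$ has degree at most two in $G$.

*Step 4: conclusion.* Let $f_m$ be the chaos kernels of $F$ over $\mathbf P$. Step 3 says that $f_m\otimes_3G^{\otimes3}=0$ for $m\ge3$ and every $G$. By polarization, $f_m=0$ for $m\ge3$. Diagonalizing the quadratic part, we obtain
$$F=\sum_j\{\lambda_j(G_j^2-1)+\gamma_jG_j\}$$
with independent standard normal $G_j\in\mathbf P$. The fourth cumulant of $F$ is $48\sum_j\lambda_j^2(\lambda_j^2+\gamma_j^2)$, and it vanishes because $F$ is normal. Hence $F\in\mathbf P$, and each $F^{(k)}\in\mathbf P_k$ is normal. Every subsequential weak limit of $\Pi_kF_n$ is a limit along some free ultrafilter, which completes the proof. ∎

### 4.6 Proof of Lemma 3.6

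Call a sequence *approximable* if, for every $\epsilon>0$, it is asymptotically within $\epsilon$ in $L^2$ of a sum $\sum_{a\le J}c_a\bar T(A_{n,a})$ with fixed $J$ and fixed coefficients. Approximable sequences form a linear space that is closed under such approximation. They have uniformly integrable squares and, by (i), only centered normal weak limits. By the Cramér–Wold device, it suffices to show that $U_k(B_n)$ is approximable.

Keep each index of $B_n$ independently with probability $\rho$, and complete the result to an $n$-set $A$ with new indices exceeding $n$. Then
$$E[\bar T(A)\mid Z_1,\dots,Z_n]=E\bar T_n+\sum_{l\ge1}\rho^lU_l(B_n).$$
Average over $J$ independent such sets, using disjoint new indices. The mean squared error is at most $E\bar T_n^2/J$, and some deterministic choice of the sets does at least as well. Since $E\bar T_n\to0$, the sequence $\sum_l\rho^lU_l(B_n)$ is approximable.

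By Stone–Weierstrass, the functions $l\mapsto\rho^l$, $0<\rho<1$, span a uniformly dense subspace of the sequences tending to zero. Approximate $l\mapsto1(l=k)$ in this way. The $U_l(B_n)$ are orthogonal with bounded total variance, so $U_k(B_n)$ is approximable. ∎

### 4.7 Proof of Corollary 2.1

We apply Lemma 3.2 in each case.

In (a), $\alpha=1-e^{-c}\le c$ and $\operatorname{Var}\nu=\sigma^2/c$. Hence $\sum_{k\ge2}v_k\le c(1+c)\sigma^2$.

In (b), $T_n^{(r)}-T_n$ has limit $N(0,r\sigma^2)$ given the data. Tracing generation $r$ back one step at a time, the fraction of original observations it uses tends to $\alpha_r$, where $\alpha_0=1$ and $\alpha_r=1-e^{-\alpha_{r-1}}$. Since $1/(1-e^{-x})\ge1/x+1/2$, we have $\alpha_r\le2/(r+2)$. Hence $\sum_{k\ge2}v_k\le4(r+1)\sigma^2/(r+2)^2$.

In (c), $\alpha=1/2$ and $\sum_k2^kv_k\le2\sigma^2$.

In all three cases every spectrum has $v_1=\sigma^2$, so $\|\bar T_n-\Pi_1\bar T_n\|\to0$. By the Lindeberg–Feller theorem, the summands of $\Pi_1\bar T_n$ satisfy Lindeberg's condition. Truncating and centering them gives an admissible $(\psi_n)$. ∎

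### 4.8 Proofs of Theorem 2.3 and Corollary 2.2

Given the resampling indices, each layer $S_j$ of the resample is an i.i.d. sample from $P$. Moreover $En_j\le n/j!$, and $n_j/n\to P\{\mathrm{Poisson}(1)\ge j\}>0$ in probability. Write $\bar\psi(A)$ for the average of $\psi$ over $A$, and $m_j=\lfloor n_j/j\rfloor$.

Fix $j$ and let $A$ be a uniformly random $m_j$-subset of $S_j$. Then
$$\sqrt{m_j}\{\hat\theta(A)-\theta-\bar\psi(S_j)\}=\sqrt{m_j}\{\bar\psi(A)-\bar\psi(S_j)\}+o_P(1).$$
Given $S_j$, the right side has limit $N(0,(1-1/j)P\psi^2)$ in probability, by the central limit theorem for sampling without replacement (Hájek, 1960). This law has unique median zero. Hence
$$\tilde\theta_j=\theta+\bar\psi(S_j)+o_P(n^{-1/2}).\tag{4.6}$$

For the high layers, choose $C$ with $P(\sqrt m|\hat\theta_m-\theta|>C)\le1/4$ for all $m$. Suppose $n_j\ge j$. If $|\tilde\theta_j-\theta|>C/\sqrt{m_j}$, then at least half of the subsets deviate by more than this amount. By Hoeffding's (1963) inequality for U-statistics, that has probability at most $\exp(-\lfloor n_j/m_j\rfloor/8)\le e^{-j/8}$. So, with probability at least $1-\sum_{j>J}e^{-j/8}$,
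$$\sum_{j>J}\frac{n_j}{\sqrt n}|\tilde\theta_j-\theta|\le C\sum_{j>J}\sqrt{\frac{2jn_j}n}+\sqrt n\,|\tilde\theta_1-\theta|\sum_{j>J}\frac{n_j}n .$$
Since $En_j\le n/j!$, the right side vanishes in probability as $n\to\infty$ and then $J\to\infty$. So does $n^{-1/2}\sum_{j>J}n_j\bar\psi(S_j)$, whose $L^2$ norm is at most $\|\psi\|\sum_{j>J}(j!)^{-1/2}$.

Finally, $\sum_jn_j=n$ and $\sum_jn_j\bar\psi(S_j)=\sum_i\psi(Z_i^*)$. With (4.6), this shows that on the resample $\sqrt n(\hat\theta_n^\sharp-\theta)=L_n^*(\psi)+o_P(1)$. This is (2.3) after truncating $\psi$, and Theorem 2.3 follows as in the first paragraph of the proof of Theorem 2.2.

For Corollary 2.2, efficiency is sufficient by Theorem 2.3. Conversely, Theorem 2.2 gives $T_n=L_n(\psi_n)+o_P(1)$. For admissible $(f_n)$, the likelihood ratio of the perturbed sample has bounded second moment $(1+Pf_n^2/n)^n$. The expansion therefore persists under the perturbation, where it gives $T_n-P(f_n\psi_n)\Rightarrow N(0,\sigma^2)$. Regularity forces $P\{f_n(\psi_n-\tilde\psi)\}\to0$. Take $f_n=\psi_n-\tilde\psi_n$, with $(\tilde\psi_n)$ admissible and converging to $\tilde\psi$ in $L^2(P)$. Then $\psi_n\to\tilde\psi$ in $L^2(P)$. ∎

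### 4.9 Proof of Theorem 2.4

We use two observations.

First, let $x\mapsto m_x$ be measurable with values in a Polish space. Let $\kappa$ be bounded and continuous, with $\kappa(m,m)=0$. For a local graph,
$$E\sum_{\{i,j\}\in\mathcal G_n}|\kappa(m_{X_i},m_{X_j})|=o(n).\tag{4.7}$$
Indeed, by Lusin's theorem, $m$ is continuous on a compact set of probability at least $1-\delta$. The expected number of edges with an endpoint outside this set is $O(\delta n)$. On short edges inside it, $\kappa$ is uniformly small.

Second, let $\mathcal C$ be a $\sigma$-field given which the $Z_i$ are independent, and let $Z'$ be a conditionally independent copy of $Z$. Let $A\subset[\![n]\!]$ be $\mathcal C$-measurable, and let $Z^A$ use $Z_i'$ in place of $Z_i$ for $i\in A$. Suppose that
$$H_n(Z)-H_n(Z^A)-H_n(Z^{A^c})+H_n(Z')=\sum_{i\in A,\,j\notin A}d_{ij},\tag{4.8}$$
where $d_{ij}$ depends only on $\mathcal C$, $(Z_i,Z_i')$ and $(Z_j,Z_j')$, and changes sign when either pair is swapped. Then asymptotic linearity implies
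$$n^{-1}\sum d_{ij}^2\to0\quad\text{in probability}.\tag{4.9}$$
To see this, note that linear terms cancel in (4.8), so the sum is $o_P(\sqrt n)$. It has the same law as $\sum\epsilon_i\epsilon_jd_{ij}$, with independent signs $\epsilon_i$. Given the $d_{ij}$, the fourth moment of this last sum is at most $81(\sum d_{ij}^2)^2$. By the Paley–Zygmund inequality, its square is at least $\frac12\sum d_{ij}^2$ with conditional probability at least $1/324$. This gives (4.9).

*Case (i).* Choose $A$ by independent fair coins, and let $\mathcal C$ be generated by $A$ and the $X_i$. Then (4.8) holds, with $d_{ij}$ equal to the multiplicity of the edge times
$$\delta_{ij}=h(Y_i,Y_j)-h(Y_i',Y_j)-h(Y_i,Y_j')+h(Y_i',Y_j').$$
Put $q(X_i,X_j)=E[1\wedge\delta_{ij}^2\mid X_i,X_j]$. This is a weakly continuous function of the two conditional laws of $Y$, and $Eq(X,X)>0$ by assumption.

Under linearity, the bounded variable $n^{-1}\sum_{\text{edges between }A\text{ and }A^c}1\wedge\delta_{ij}^2$ tends to zero, by (4.9). But by (4.7) and the absence of isolated vertices, its mean is
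$$\frac1{2n}E\sum_{\{i,j\}\in\mathcal G_n}q(X_i,X_j)\ge\frac14Eq(X,X)-o(1).$$
This is a contradiction.

*Case (ii).* Let $A$ be the set of controls, and let $\mathcal C$ be generated by the treatments and the control covariates. Let $\mathcal J(x)$ be the set of the $M$ controls nearest to $x$. The terms of treated units do not involve control outcomes, so they cancel in (4.8). Thus (4.8) holds with
$$d_{ij}=-M^{-1}\{1(i\in\mathcal J(X_j))-1(i\in\mathcal J(X_j'))\}(Y_i-Y_i').$$
Let $i(j)$ be the control nearest to $X_j$. Under linearity, (4.9) forces the bounded variable
$$n^{-1}\sum_{j\notin A}1\{i(j)\notin\mathcal J(X_j')\}\,\big\{1\wedge(Y_{i(j)}-Y_{i(j)}')^2\big\}$$
to tend to zero.

The indicator equals one with probability tending to one, because matches converge to their targets and $X_j\ne X_j'$ almost surely. Put $q(x)=E[1\wedge(Y-Y')^2\mid X=x,D=0]$. For bounded measurable $q$, its value at the nearest neighbor of an independent point from the same law converges in $L^1$ to its value at that point (Stone, 1977). The treated and control covariate laws have bounded density ratios, so this also holds for treated points. The mean of the displayed variable therefore tends to $P(D=1)E[q(X)\mid D=1]>0$, again a contradiction. ∎

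### 4.10 Proof of Theorem 2.5

Lin and Han (2022, Theorems 1.1 and 1.3, Proposition 1.2) prove that $\sigma^2$ exists and is positive, that (2.1) holds, and that, up to an error vanishing in $L^2$, $T_n$ equals the centered form of
$$\frac6{\sqrt n}\Big\{\sum_{i<n}U_{[i]}\wedge U_{[i+1]}+\sum_ig(Y_i)\Big\},\qquad g(y)=E[P(Y\ge y\mid X)^2].$$

Regard $t\mapsto1(U_i>t)$ as an element of $L^2[0,1]$. Write it as $m_i+\varepsilon_i$, where $m_i$ is its conditional mean given $X_i$. With $\ell(Z_i)=\langle\varepsilon_i,m_i\rangle+\frac12\|m_i\|^2$,
$$U_i\wedge U_j=\langle\varepsilon_i,\varepsilon_j\rangle+\ell(Z_i)+\ell(Z_j)+r_{ij},\qquad|r_{ij}|\le3\|m_i-m_j\|.$$
Deleting one observation changes at most three terms of $\sum_ir_{[i][i+1]}$, and these involve only that observation and its two neighbors. The Efron–Stein inequality and (4.7) show that this sum has variance $o(n)$. Therefore, in $L^2$,
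$$T_n=L_n(\psi)+Q_n+o(1),\qquad Q_n=\frac6{\sqrt n}\sum_{i<n}\langle\varepsilon_{[i]},\varepsilon_{[i+1]}\rangle,\tag{4.10}$$
where $\psi$ is $12\ell+6g$ minus its mean. Also $E[Q_n\mid Z_i]=0$ for every $i$.

*The spectrum.* Take two $n$-samples sharing $s$ points, with $s/n\to\rho\in(0,1)$, and put $N=2n-s$. Given the $X_i$, terms on distinct edges are uncorrelated, and the term on $\{i,j\}$ has variance $\iint C_{X_i}C_{X_j}$. An edge belongs to both samples exactly when its endpoints are shared and are adjacent in the pooled order. The sample labels are independent of the pooled order statistics. By (4.7), the covariance of the two values of $Q_n$ is therefore
$$\frac{36}n\cdot\frac{s(s-1)}{N(N-1)}\Big\{N\,E\iint C_X^2+o(N)\Big\}\longrightarrow\frac{\rho^2}{2-\rho}\,\tau^2=\tau^2\sum_{k\ge2}2^{1-k}\rho^k.$$
The same computation with $s=n$ gives $\operatorname{Var}Q_n\to\tau^2$. Comparison with (2.2) yields the stated spectrum. Moreover, $\tau=0$ would make $U$, and hence $Y$, a function of $X$. So $T_n$ is not asymptotically linear, and by Theorem 2.2 no version is jointly consistent.

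*Joint normality.* Take a linear combination of (4.10) over finitely many $n$-samples, and condition on all the $X_i$. The conditional mean is a normalized sum of independent bounded variables. The remainder is $n^{-1/2}$ times a sum of $O(n)$ bounded variables whose dependency graph has bounded degree. Such a sum is asymptotically normal unless its variance is negligible (Baldi and Rinott, 1989). The conditional variance of the remainder changes by $O(1/n)$ when one $X_i$ changes, so it concentrates at its mean. Along subsequences, the two parts thus converge to independent, possibly degenerate, normal variables. This proves condition (i) of Theorem 2.1.

With $\lambda=e/(e-1)$, condition (ii) reads
$$\lambda(\sigma^2-\tau^2)+\frac{\lambda^2}{2-\lambda}\,\tau^2\le2\sigma^2,$$
which rearranges to $\tau^2\le(e-2)^2\sigma^2/(2e)$. ∎
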